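# Preselected Photons below the 67% Limit: The Exact Detection Efficiency for Any Number of Settings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Photons preselected in an unequal polarization superposition permit a loophole-free Bell experiment when the detection efficiency exceeds 2/3. We find the exact limit that replaces 2/3 when the photons may carry further modes, for any numbers of stations and settings and for any individual efficiencies. For two stations with $m$ settings each it is $2/(m+1)$, that is, 50% for three settings and 40% for four. No theory that forbids signaling can do better. This proves a conjecture of Massar and Pironio and shows that quantum mechanics attains their bounds. Since the optimal experiment needs very many modes, we also give smaller ones. Their limits are 57.1% with eight modes and 66.26% with three, so that two qutrits already suffice to go below 2/3.

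## I. INTRODUCTION

The efficiency that a Bell experiment demands of its detectors has been lowered in several steps. Eberhard [1] showed that unequal superpositions of two polarizations bring it from 83% down to 2/3. Pavičić [2] proposed to prepare such superpositions without loss of counts, by preselecting two photons through the interference of their companions, a form of entanglement swapping [3]. Preselection and unequal superpositions were both used in the loophole-free experiments of 2015 [4].

Lower values have been found for photons with $d>2$ modes (see Ref. [5] for a recent review). Massar [6] obtained an efficiency exponentially small in $d$ with $2^d$ settings. Vértesi, Pironio, and Brunner [7] reached 61.8% with $d=4$ and four settings. To our knowledge this is still the lowest symmetric two-station value for so few settings, and $d=4$ is the smallest dimension in which 2/3 has been passed. Several qubit pairs carried by one pair of photons [8] give 69.3% for $d=16$ [9] and about 46.9% for $d=512$ [10]. Xu *et al.* [11] obtained 51.6% for $d=16$ with 4320 settings and 32.6% for $d=32$ with $2^{30}$ settings.

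In the opposite direction, Massar and Pironio [12] constructed a local model for two stations with $m_1$ and $m_2$ settings at the efficiency $(m_1+m_2-2)/(m_1m_2-1)$. For $N$ stations with $m$ settings each they conjectured a model at $N/[(N-1)m+1]$ and verified it by computer for $N\le500$. These bounds are attained for two settings [1,13], and the second is approached when the number of stations grows [14]. Whether they can be attained with more than two settings was left open.

In this paper we settle both questions. Let station $i=1,\dots,N$ have $m_i\ge2$ settings and the efficiency $\eta_i>0$. We show that a violation of local realism is possible **if and only if**

$$
\sum_{i=1}^N\lambda_i>1,\qquad\text{where}\qquad \lambda_i=\max\left\{0,\ \frac{m_i-1/\eta_i}{m_i-1}\right\}. \tag{1}
$$

In Section II we extend the preselection of Ref. [2] to an arbitrary pure state of two $d$-mode photons. In Section III we prove that condition (1) is necessary and sufficient. In Section IV we turn to experiments with few modes, first with equal and then with unequal superpositions.

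## II. PRESELECTION ON A MULTIPORT BEAM SPLITTER

Let each photon occupy one of $d$ modes $|j\rangle$, for instance time bins combined with polarization, and let the photons be otherwise indistinguishable. Two independent sources emit the pairs $1'$–$1$ and $2'$–$2$, each in the state

$$
|\Phi_d\rangle=\frac1{\sqrt d}\sum_j|j\rangle|j\rangle . \tag{2}
$$

We assume that each source emits exactly one pair. Double emissions, which occur in down-conversion, would spoil the preselection [15].

Photons $1'$ and $2'$ travel to the measuring stations. Photons 1 and 2 pass through filters $T_1$ and $T_2$. These can be any $d\times d$ matrices of norm at most one, since such a matrix factorizes into two unitary ones [16] and an attenuation of each mode.

As in the teleportation scheme of Luo *et al.* [17], we add $d-2$ auxiliary photons, each in the state $d^{-1/2}\sum_j|j\rangle$. These and photons 1 and 2 enter separate ports of a balanced $d$-port beam splitter, which sends each of them to its first exit with the amplitude $d^{-1/2}$ and leaves the mode unchanged. Behind that exit every mode has its own detector. A run is preselected when all $d$ detectors fire.

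For this to happen the $d$ photons must all reach the exit in different modes. Suppose photons 1 and 2 enter in modes $j$ and $k$. If $j=k$, the event is impossible. Otherwise the auxiliary photons fill the remaining modes in $(d-2)!$ ways, each with the amplitude $d^{-d/2}d^{-(d-2)/2}=d^{1-d}$. Photons $1'$ and $2'$ are therefore left in the unnormalized state

$$
\frac{(d-2)!}{d^{\,d}}\sum_{j,k}\left(T_1^{\mathsf T}KT_2\right)_{jk}|j\rangle_{1'}|k\rangle_{2'},\qquad K_{jk}=1-\delta_{jk}. \tag{3}
$$

The eigenvalues of $K$ are $d-1$ and $-1$, so $T_2=K^{-1}$ is an admissible filter. Choosing $T_1=\Gamma^{\mathsf T}$ then prepares any normalized state $\sum\Gamma_{jk}|j\rangle|k\rangle$.

As in Ref. [2], no filter stands in the paths of photons $1'$ and $2'$. Losses in the filters and the preselection detectors reduce only the rate of preselected runs. The preselection is made independently of the settings, and every preselected run is kept, whether or not the stations register anything.

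## III. THEORY OF THE EFFICIENCY LIMIT

We use the standard description of losses [12]. Station $i$ receives one particle and registers it with the probability $\eta_i$, independently of the setting, the outcome, and the other stations. Otherwise the station is *silent*. Every measurement has finitely many outcomes.

A local model is a mixture of deterministic *instructions*, each of which assigns an outcome or silence to every setting of every station. We say that a setting is *answered* if it is assigned an outcome. To prove a linear Bell inequality it suffices to check it for every instruction.

We first show that the statistics are local whenever $\sum_i\lambda_i\le1$. About the lossless probabilities we assume only that they are no-signaling. We may take $\eta_i\ge1/m_i$, because additional losses can be introduced locally and raising $\eta_i$ to $1/m_i$ leaves $\lambda_i=0$.

Consider three linear operations on the probabilities. The operation $I_i$ leaves the outcome of station $i$ unchanged. The operation $D_i$ replaces that outcome by silence and multiplies the probabilities by $m_i-1$. Finally, $G_i=I_i+D_i$, so that $G_i/m_i$ describes a detector of efficiency $1/m_i$. From Eq. (1) we have

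$$
1/\eta_i-1=(1-\lambda_i)(m_i-1), \tag{4}
$$

and the actual detector is therefore described by $\eta_i(G_i-\lambda_iD_i)$.

Take a product of one operation per station, at most one of which is an $I$. Up to a positive factor it yields local statistics, by the guessing model of Ref. [12]. The hidden variable contains a uniformly random guess of the setting at every $G$ station, together with outcomes drawn from the joint distribution for the guessed settings. A $G$ station gives its outcome if the guess is right and is silent otherwise. A $D$ station is always silent. The $I$ station draws its outcome from the distribution conditioned on its actual setting and on the hidden variable. This gives the correct joint probabilities because, by no-signaling, the distribution at the $G$ stations does not depend on the other settings.

It remains to write the actual losses as a positive combination of such products. For a set $U$ of stations let $\lambda_U$, $D_U$, and $G_U$ denote products over $U$, and let $U^c$ be its complement. Then

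$$
\prod_i(G_i-\lambda_iD_i)=\sum_U(-1)^{|U|}\lambda_UD_UG_{U^c}. \tag{5}
$$

Every set of odd size is, in exactly one way, of the form $U\cup\{i\}$ with $|U|$ even and $i>\max U$, where $\max\emptyset=0$. We group its term with that of $U$ and substitute $D_i=G_i-I_i$ for the added station. The right side of Eq. (5) becomes

$$
\sum_{|U|\ \rm even}\lambda_UD_U\left[\Bigl(1-\sum_{i>\max U}\lambda_i\Bigr)G_{U^c}+\sum_{i>\max U}\lambda_i\,I_i\,G_{U^c\setminus\{i\}}\right]. \tag{6}
$$

For $\sum_i\lambda_i\le1$ all coefficients are nonnegative, and each product contains at most one $I$. The observed statistics are thus a nonnegative combination of normalized local statistics. The weights add up to one because the observed statistics are normalized too. Hence condition (1) is necessary.

Now let $\sum_i\lambda_i>1$. We ignore the stations with $\lambda_i=0$ and let $N$ count the others. Since $\lambda_i\le1$, at least two remain.

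We let the particles carry many qubit pairs, as in Refs. [8–10]. There each pair has a setting of its own, so that the number of settings grows with the number of pairs. Here the number of settings stays fixed. The pairs serve to expose every instruction that answers two settings at each of two stations.

Label the settings of station $i$ by distinct strings of $L_i=\lceil\log_2m_i\rceil$ binary digits. For any two stations $i<j$ and any digit positions $\mu\le L_i$ and $\nu\le L_j$, let the two stations share a *block* of $n$ independent singlets of visibility $v>2^{-1/2}$. There are $R=\sum_{i<j}L_iL_j$ blocks. All qubits of a station are carried by its one particle.

On every pair of this block the stations perform the optimal Clauser–Horne–Shimony–Holt measurements [18]. Station $i$ takes digit $\mu$ of its setting as the input, and station $j$ takes digit $\nu$ of its setting. A pair *succeeds* if the sum of its two output bits equals the product of the two digits modulo 2. For all inputs this happens with the probability $p=\frac12+\frac{v}{2\sqrt2}>\frac34$.

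We call a run *faulty* if all stations fire and at most $3n/4$ pairs succeed in some block. By Hoeffding's inequality [19], $n$ independent trials give at most $3n/4$ successes with a probability not exceeding $\exp[-2n(p-\frac34)^2]$. The fraction $e$ of faulty runs among the $N$-fold coincidences therefore satisfies

$$
e\le R\exp\left[-n(\sqrt2\,v-1)^2/8\right]. \tag{7}
$$

Let the $M=\prod_im_i$ combinations of settings be equally probable. Denote by $C$ the probability that all stations fire, by $F$ that of a faulty run, and by $Q_i$ the probability that station $i$ alone is silent. Every local model obeys

$$
(N-1)(C-MF)\le\sum_i\frac{Q_i}{m_i-1}. \tag{8}
$$

To prove this, take an instruction that answers $k_i$ settings at station $i$. There are three cases.

(i) Some $k_i$ is zero. Then $C=0$ and the inequality holds.

(ii) All $k_i$ are positive and at least $N-1$ of them equal one. Each of the latter stations has $Q_i=(m_i-1)C$, so the right side is at least $(N-1)C$.

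(iii) All $k_i$ are positive and two stations $i<j$ have $k_i,k_j\ge2$. Fix an answered setting at every other station. Take two answered settings of station $i$, which differ in some digit $\mu$, and two of station $j$, which differ in some digit $\nu$. Consider one pair of the corresponding block under the four resulting combinations. The four sums of output bits add up to 0 modulo 2, since each bit occurs twice, whereas the four products of digits add up to 1. The pair thus fails at least once. The block has at most $3n$ successes in the four combinations together, so one combination is faulty. Hence $MF\ge1\ge C$, and the left side is not positive.

Quantum mechanics gives $C=\prod_i\eta_i$, $F=eC$, and, by Eq. (4), $Q_i=(1-\lambda_i)(m_i-1)C$. Inequality (8) is therefore violated when $\sum_i\lambda_i-1>(N-1)Me$. By Eq. (7) this is guaranteed for

$$
n>\frac{8}{(\sqrt2\,v-1)^2}\,\ln\frac{(N-1)MR}{\sum_i\lambda_i-1}. \tag{9}
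$$

Hence condition (1) is also sufficient, and a finite-dimensional state with projective measurements is enough.

For equal efficiencies, condition (1) reads

$$
\eta>\frac{m_1+m_2-2}{m_1m_2-1}\quad(N=2),\qquad\qquad \eta>\frac{N}{(N-1)m+1}\quad(\text{all }m_i=m). \tag{10}
$$

Thus the conjecture of Massar and Pironio holds for every $N$, and both of their bounds are exact. A third setting at only one of two stations lowers the limit from 2/3 to 3/5. Three settings at both stations give 1/2, and four give 2/5, compared with 61.8% in Ref. [7]. For $N=2$ and $\eta_1=1$, condition (1) reduces to the known result $\eta_2>1/m_2$ [7].

The limit does not depend on the visibility of the individual pairs, provided that their errors are independent and $v>2^{-1/2}$. For a single singlet Ref. [2] requires $\eta(1+v\sqrt2)>2$. Here a lower visibility only increases $n$.

## IV. FEW MODES AND UNEQUAL SUPERPOSITIONS

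The construction above determines the limit but is not economical. For two stations with three settings, $v=1$, and $\eta=55\%$, Eq. (9) asks for about a thousand qubits on each photon. We now give much smaller two-station experiments, whose states can be preselected according to Eq. (3). We call the observers Alice and Bob.

We start with the equal superposition (2) and expose every instruction that answers *three* settings on each side. For this we use observables such that any three settings of Alice and any three of Bob contain a Mermin–Peres square [20], whose use as a Bell test is due to Cabello and Aravind [21].

Let $q$ be a power of 2 and $\mathbb F_q$ the field with $q$ elements. Put $\chi(c)=(-1)^{{\rm Tr}\,c}$, where Tr is the trace onto $\mathbb F_2$. Then $\chi(c+c')=\chi(c)\chi(c')$, and $\chi$ takes both values $\pm1$. For vectors $s=(s',s'')$ and $w=(w',w'')$ in $\mathbb F_q^2$ put $s\wedge w=s'w''+s''w'$. This form is symmetric and vanishes exactly for linearly dependent vectors. We label $d=q^2$ modes by $z\in\mathbb F_q^2$ and define

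$$
O(s,w)|z\rangle=\chi(s''\,w\wedge z)\,|z+s'w\rangle . \tag{11}
$$

Direct substitution gives $O(cs,w)=O(s,cw)$ for $c\in\mathbb F_q$, and

$$
\begin{aligned}
O(s,w_1)\,O(s,w_2)&=\chi(s's''\,w_1\wedge w_2)\,O(s,w_1+w_2),\\
O(s_1,w)\,O(s_2,w)&=O(s_1+s_2,w).
\end{aligned} \tag{12}
$$

Each $O$ is a real orthogonal matrix whose square is the identity. It is therefore a symmetric observable with the values $\pm1$, and $O\otimes O|\Phi_d\rangle=|\Phi_d\rangle$.

A setting is one of the $m=q+1$ lines through the origin of $\mathbb F_q^2$. Alice measures all $O(s,w)$ with $s$ on her line, and Bob all $O(s,w)$ with $w$ on his line. By Eq. (12) each of these families commutes. An outcome is a list of joint eigenvalues, and so it obeys the product rules (12). We now call a coincidence *faulty* if the two lists disagree on an observable with $s$ on Alice's line and $w$ on Bob's. For the state (2) this never happens.

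Suppose an instruction answers three lines on each side. Choose nonzero vectors on these lines with $s_1+s_2+s_3=0$ and $w_1+w_2+w_3=0$, and consider the nine observables $O(s_i,w_j)$. By Eq. (12), Bob's three values for a fixed $j$ multiply to $+1$, so all nine of his values do. Alice's three values for a fixed $i$ multiply to $\chi(s_i's_i''\,w_1\wedge w_2)$. Since $\sum_is_i's_i''=s_1\wedge s_2$, her nine values multiply to

$$
\chi\bigl[(s_1\wedge s_2)(w_1\wedge w_2)\bigr]. \tag{13}
$$

The argument of $\chi$ is not zero. Rescaling all $w_j$ by $c\ne0$ multiplies it by $c^2$, and every element of $\mathbb F_q$ is a square. We can thus make expression (13) equal to $-1$. At least one of the nine combinations of settings is therefore faulty.

With $C$, $F$, and $Q_i$ defined as before, we obtain the Bell inequality

$$
C-9F\le\frac{2}{m-2}\,(Q_1+Q_2). \tag{14}
$$

Indeed, let Alice answer $k$ settings and Bob $l$. If $k,l\ge3$, averaging over all choices of three answered settings on each side gives $F\ge C/9$. If $k\le2$, then $C=kl/m^2$ and $Q_1=(m-k)l/m^2\ge(m-2)C/2$. The case $l\le2$ is the same with $Q_2$.

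If a fraction $e<1/9$ of the observed coincidences is faulty, inequality (14) is violated for

$$
\eta>\frac{4}{4+(m-2)(1-9e)}. \tag{15}
$$

With five settings and $d=16$ this is 57.1% for $e=0$ and 59.4% for $e=1\%$. With nine settings and $d=64$ it is 36.4% and 38.6%, respectively. The ideal value $4/(m+2)$ is within a factor of two of the exact limit, with only $(m-1)^2$ modes.

An unequal superposition lowers this value further. Let the photons carry a polarization in addition to the $q^2$ modes, and preselect the state

$$
\frac{|HH\rangle+r|VV\rangle}{\sqrt{1+r^2}}\otimes|\Phi_{q^2}\rangle,\qquad r>0. \tag{16}
$$

Each observer places a polarizer in front of the measurement just described. In its *straight* position it transmits $|V\rangle$. In its *tilted* position it transmits $(|V\rangle\pm\sqrt r\,|H\rangle)/\sqrt{1+r}$, with the upper sign for Alice and the lower for Bob. Each observer thus has $2m$ settings. As in the arguments of Eberhard [1] and Hardy [22], the photons never pass two tilted polarizers together.

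Let $C$ now be the coincidence probability for two straight polarizers. Let $Q_1$ be the probability that Alice, with a tilted polarizer, is silent while Bob, with a straight one, fires, and let $Q_2$ be the same with the roles exchanged. All three are averaged over the lines. Let $Z$ be the sum, over all combinations of settings, of the probabilities of the forbidden events, namely faulty coincidences and coincidences behind two tilted polarizers. Then

$$
C-Z\le\frac2m\,(Q_1+Q_2). \tag{17}
$$

An instruction that produces a forbidden event has $Z\ge1$ and satisfies this inequality. In any other instruction one observer, say Alice, answers no tilted setting. Let her answer $k$ straight settings, and let Bob answer $l$ straight and $l'$ tilted ones. Inequality (17) then reads

$$
kl\le2l+2k(1-l'/m).
$$

This is clear for $k\le2$. For $k\ge3$ the absence of faults requires $l,l'\le2$, and so $(k-2)l\le2(k-2)\le2k(1-l'/m)$, because $k\le m$.

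With $\rho=r^2/(1+r^2)$, the state (16) gives $Z=0$, $C=\eta^2\rho$, and $Q_1=Q_2=\eta\rho\,[1-\eta/(1+r)]$. Inequality (17) is violated for

$$
\eta>\frac{4}{m+4/(1+r)}\ \longrightarrow\ \frac4{m+4}\qquad(r\to0). \tag{18}
$$

For $q=2$, that is, with eight modes and six settings, the required efficiency is 60.3% at $r=0.1$ and tends to $4/7=57.1\%$. For $q=4$, with 32 modes and ten settings, it tends to $4/9=44.4\%$.

Let us finally show that three modes suffice to go below 2/3. We preselect the state

$$
\frac{|00\rangle+|11\rangle+r|22\rangle}{\sqrt{2+r^2}}, \tag{19}
$$

which has the form used in Ref. [7], and put

$$
|\xi\rangle=\frac{|2\rangle+\sqrt r\,|0\rangle}{\sqrt{1+r}},\qquad |\zeta\rangle=\frac{|2\rangle-\sqrt r\,|0\rangle}{\sqrt{1+r}}.
$$

The detectors project on the following vectors, given up to normalization, with real parameters $a$ and $b$:

$$
\begin{aligned}
\text{Alice:}\quad&A_\pm:\ |2\rangle\pm ra|1\rangle,\qquad X:\ |\xi\rangle,\qquad X_\pm:\ |\xi\rangle\pm|1\rangle;\\
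\text{Bob:}\quad&B_\pm:\ |2\rangle\pm rb|1\rangle,\qquad Y:\ |\zeta\rangle,\qquad Y_\pm:\ |\zeta\rangle\pm|1\rangle,\qquad B_0:\ |2\rangle.
\end{aligned} \tag{20}
$$

Here $X_+$ and $X_-$ are two outcomes of one setting, and so are $Y_+$ and $Y_-$. Every other symbol is a setting with a single detector. Alice thus has four settings and Bob five.

We use the same symbols for variables that equal 1 if the detector fires and 0 otherwise, so that $X_++X_-\le1$ and $Y_++Y_-\le1$. With $\bar A=(A_++A_-)/2$ and $\bar B=(B_++B_-)/2$ we define

$$
\begin{aligned}
J={}&2\bar A\bar B+2\bar AB_0+\bar AY+XB_0+(A_+-A_-)(Y_+-Y_-)\\
&+\tfrac12(X_+-X_-)(B_+-B_-)-3\bar A-\bar B-B_0,\\
Z={}&XY+X(Y_++Y_-)+(X_++X_-)Y.
\end{aligned} \tag{21}
$$

Every local model obeys

$$
\langle J\rangle\le8\langle Z\rangle. \tag{22}
$$

The first six terms of $J$ add up to less than 8, so we need only show that $J\le0$ for an instruction with $Z=0$. This follows by adding the three inequalities

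$$
2\bar A\bar B\le(\bar B+A_+A_-)Y+(\bar A+B_+B_-)(1-Y), \tag{23}
$$

$$
\bar BY+B_+B_-(1-Y)\le\bar B-\tfrac12(X_+-X_-)(B_+-B_-), \tag{24}
$$

$$
A_+A_-Y\le A_+Y_-+A_-Y_++S, \tag{25}
$$

where $S=B_0(1-X)+A_+(1-Y_+-B_0)+A_-(1-Y_--B_0)$.

For inequality (23), note that $2\bar A\bar B\le\bar B+A_+A_-$, because either $\bar A\le\frac12$ or $A_+A_-=1$. In the same way $2\bar A\bar B\le\bar A+B_+B_-$.

Inequality (24) is an equality for $Y=1$, since $Z=0$ then forces $X_\pm=0$. For $Y=0$ it follows from $B_+B_-=\bar B-\frac12|B_+-B_-|$.

For inequality (25) we first check that $S\ge0$. This is clear for $B_0=0$. For $B_0=1$ we have $S=1-X-A_+Y_+-A_-Y_-$, and $Z=0$ implies $X+Y_++Y_-\le1$. It remains to consider $A_+A_-Y=1$, which forces $X=0$. Then either $Y_++Y_-=1$, and the first two terms on the right add up to 1, or $Y_\pm=0$ and $S=2-B_0\ge1$. This proves inequality (22).

For the state (19) the amplitudes of $|\xi\rangle|\zeta\rangle$, $|\xi\rangle|1\rangle$, and $|1\rangle|\zeta\rangle$ vanish, so $\langle Z\rangle=0$ exactly. In units of $r^2/(2+r^2)$, and up to terms of order $r$, the other probabilities are

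$$
\begin{aligned}
&\langle\bar A\rangle=\eta(1+a^2),\qquad\langle\bar B\rangle=\eta(1+b^2),\qquad\langle B_0\rangle=\eta,\\
&\langle\bar A\bar B\rangle=\langle\bar AB_0\rangle=\langle\bar AY\rangle=\langle XB_0\rangle=\eta^2,\\
&\langle A_+Y_\pm\rangle=\langle A_-Y_\mp\rangle=\tfrac12\eta^2(1\pm a)^2,\\
&\langle X_\pm B_+\rangle=\langle X_\mp B_-\rangle=\tfrac12\eta^2(1\pm b)^2.
\end{aligned} \tag{26}
$$

Consequently

$$
\langle J\rangle=\frac{\eta r^2}{2+r^2}\Bigl[\eta(6+4a+2b)-5-3a^2-b^2+O(r)\Bigr]. \tag{27}
$$

For $a=2\eta/3$ and $b=\eta$ the bracket tends to $\frac73\eta^2+6\eta-5$, which equals $1/27>0$ at $\eta=2/3$. Inequality (22) is thus violated, for sufficiently small $r$, whenever

$$
\eta>\frac{\sqrt{186}-9}{7}\approx0.6626. \tag{28}
$$

## V. CONCLUSION

The 67% limit of preselected photons is the two-setting case of condition (1). When that condition fails, the decomposition (6) gives a local model for every no-signaling correlation. When it holds, singlets measured one by one violate inequality (8). The lowest efficiency is thereby known exactly for all numbers of stations and settings. For two stations with $m$ settings it is $2/(m+1)$.

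With few modes we obtained the limits (15), (18), and (28). To our knowledge 66.26% is the first value below 2/3 for two qutrits, and 57.1% is the lowest value for eight modes. For 16 and 32 modes Ref. [11] reaches lower values than ours, but with 4320 and $2^{30}$ two-outcome settings, where we use five and ten many-outcome ones.

These are theoretical limits. The preselection (3) assumes ideal sources, and its rate falls rapidly with $d$. The values (18) and (28) neglect background counts, and the gain for qutrits is too small to be of practical use. Of the small schemes, the one best suited to an experiment is that of Eq. (15), which tolerates errors at the percent level. We have not determined the optimal efficiency in any fixed dimension, nor whether two qubits can go below 2/3.

## REFERENCES

1. P. H. Eberhard, Phys. Rev. A **47**, R747 (1993).
2. M. Pavičić, J. Opt. Soc. Am. B **12**, 821 (1995); arXiv:quant-ph/9908024.
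3. M. Żukowski, A. Zeilinger, M. A. Horne, and A. K. Ekert, Phys. Rev. Lett. **71**, 4287 (1993).
4. B. Hensen *et al.*, Nature **526**, 682 (2015); M. Giustina *et al.*, Phys. Rev. Lett. **115**, 250401 (2015); L. K. Shalm *et al.*, Phys. Rev. Lett. **115**, 250402 (2015).
5. T. S. Sarubi, S. Zamora, M. Alves, V. F. Alves, G. Viswanathan, and R. Chaves, arXiv:2601.00077.
6. S. Massar, Phys. Rev. A **65**, 032121 (2002).
7. T. Vértesi, S. Pironio, and N. Brunner, Phys. Rev. Lett. **104**, 060401 (2010).
8. J. Barrett, D. Collins, L. Hardy, A. Kent, and S. Popescu, Phys. Rev. A **66**, 042111 (2002).
9. I. Márton, E. Bene, and T. Vértesi, arXiv:2103.10413.
10. N. Miklin, A. Chaturvedi, M. Bourennane, M. Pawłowski, and A. Cabello, Phys. Rev. Lett. **129**, 230403 (2022). The value for $d=512$ is as quoted in Ref. [11].
11. Z.-P. Xu, J. Steinberg, J. Singh, A. J. López-Tarrida, J. R. Portillo, and A. Cabello, Quantum **7**, 922 (2023).
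12. S. Massar and S. Pironio, Phys. Rev. A **68**, 062109 (2003); arXiv:quant-ph/0210103, Theorem 1 and Conjecture 2.
13. J.-Å. Larsson and J. Semitecolos, Phys. Rev. A **63**, 022117 (2001).
14. H. Buhrman, P. Høyer, S. Massar, and H. Röhrig, Phys. Rev. Lett. **91**, 047903 (2003); see also K. F. Pál and T. Vértesi, arXiv:1508.01494.
15. P. Kok and S. L. Braunstein, arXiv:quant-ph/9907016.
16. M. Reck, A. Zeilinger, H. J. Bernstein, and P. Bertani, Phys. Rev. Lett. **73**, 58 (1994).
17. Y.-H. Luo *et al.*, Phys. Rev. Lett. **123**, 070505 (2019).
18. J. F. Clauser, M. A. Horne, A. Shimony, and R. A. Holt, Phys. Rev. Lett. **23**, 880 (1969).
19. W. Hoeffding, J. Am. Stat. Assoc. **58**, 13 (1963).
20. N. D. Mermin, Phys. Rev. Lett. **65**, 3373 (1990); A. Peres, Phys. Lett. A **151**, 107 (1990).
21. A. Cabello, Phys. Rev. Lett. **87**, 010403 (2001); P. K. Aravind, Found. Phys. Lett. **15**, 397 (2002).
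22. L. Hardy, Phys. Rev. Lett. **71**, 1665 (1993).
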